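# The sharp Sobolev threshold for stability of the Big Bang and the Big Crunch of the Einstein-scalar field FLRW solution with spatial topology $\mathbb S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Speck proved that the Big Bang and the Big Crunch of the closed FLRW solution to the Einstein-scalar field system are stable under perturbations that are small in $H^{17}\times H^{16}$. We show that stability in $H^s\times H^{s-1}$ holds if and only if $s>2$. For $s>2$, all smooth data that are close to the FLRW data in this norm develop curvature singularities in both time directions, with smooth asymptotic data close to those of FLRW. No symmetry is assumed, and the second fundamental form of the data may be arbitrarily large in $L^\infty$. For $s=2$, we construct smooth, arbitrarily small perturbations that form a singularity at which the Weyl curvature dominates the Ricci curvature.

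## 1. Introduction

We study the Einstein-scalar field equations in four spacetime dimensions,
$$\mathbf{Ric}=d\phi\otimes d\phi,\qquad \Box_{\mathbf g}\phi=0.\tag{1.1}$$
Let $\gamma$ be the unit round metric on $\mathbb S^3$ and let $c=\sqrt{3/2}$. The Friedmann–Lemaître–Robertson–Walker (FLRW) solution is
$$\mathbf g=\sin2\eta\,(-d\eta^2+\gamma),\qquad \phi=c\log\tan\eta,\qquad 0<\eta<\pi/2.\tag{1.2}$$
It has a Big Bang at $\eta=0$ and a Big Crunch at $\eta=\pi/2$. Speck [Sp] proved that both singularities are stable under perturbations of the data at $\eta=\pi/4$. We determine exactly how many derivatives of the perturbation have to be small.

### 1.1. Rough statement of the main results

We write $|\mathbf{Ric}|^2$ and $|\mathbf{Weyl}|^2$ for the complete contractions of these tensors with themselves.

**Theorem 1.1 (The threshold is $s=2$; rough version).** *Consider smooth initial data for (1.1) on $\mathbb S^3$.*

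1. *Let $s>2$. If the data are sufficiently close to the FLRW data in $H^s\times H^{s-1}$, then their maximal development is causally geodesically incomplete in both time directions, and $|\mathbf{Ric}|^2$ blows up at both ends. The rescaled solution converges in $C^\infty$ at each end, to limits that are uniformly close to the FLRW ones. In particular, the Kasner exponents are close to $1/3$, and $|\mathbf{Weyl}|^2/|\mathbf{Ric}|^2$ is uniformly small near both singularities.*
2. *This is false for $s\le2$. There are data arbitrarily close to the FLRW data in $H^2\times H^1$ whose development contains incomplete null geodesics along which $|\mathbf{Weyl}|^2\to\infty$ and eventually $|\mathbf{Weyl}|^2\ge8|\mathbf{Ric}|^2$.*

The precise statement is Theorem 9.1. Smoothness is only a qualitative assumption: the size of the neighborhood in part 1 does not depend on any higher norm of the data. We describe the asymptotics in a harmonic time function, whereas [Sp] uses constant mean curvature slices.

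### 1.2. Prior work

Stable Big Bang formation without symmetry was first proved by Rodnianski and Speck [RS1, RS2], on $\mathbb T^3$. The norm in [RS2] controls nine derivatives of the metric, and the norm in [Sp] controls seventeen. Fajman and Urban [FU] treated negative spatial curvature. Fournodavlos, Rodnianski and Speck [FRS] covered all subcritical Kasner solutions.

Oude Groeniger, Petersen and Ringström [OPR] gave a criterion that needs no background solution, and deduced stability for many recollapsing solutions. The corresponding smooth asymptotics are in [FR]. Localized theorems appear in [BO, BOZ, Z, F].

Many of these results cover backgrounds that we do not consider. To our knowledge, however, they all use norms that control at least one derivative of the metric pointwise, which requires $s>5/2$, and no sharp exponent was known for any background.

For the local Cauchy problem, the range $s>2$ is due to Klainerman and Rodnianski [KR] in vacuum and to Smith and Tataru [ST] for general quasilinear wave equations. The vacuum theory reaches $s=2$ [KRS]. Our counterexample at $s=2$ is smooth and concerns only the behavior at the singularity.

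The linear theory suggests the threshold. Li [WL] showed that the leading asymptotic coefficient of a wave at a Kasner singularity is half a derivative smoother than the wave's initial time derivative. It thus lies in $H^{s-1/2}$, which embeds in $L^\infty$ exactly when $s>2$.

### 1.3. The initial value problem

Data $(\mathring h,\mathring k,\mathring\phi,\mathring\pi)$ consist of a metric, a second fundamental form (positive for expansion), the scalar field and its normal derivative. They satisfy
$$\mathrm{Scal}[\mathring h]-|\mathring k|^2+(\operatorname{tr}\mathring k)^2=\mathring\pi^2+|d\mathring\phi|^2,\qquad \operatorname{div}\mathring k-d\operatorname{tr}\mathring k=\mathring\pi\,d\mathring\phi.\tag{1.3}$$
Smooth data have a unique maximal globally hyperbolic development [CG]. We measure the distance to the FLRW data by
$$\mathcal D_s=\|\mathring h-\gamma\|_{H^s}+\|\mathring k\|_{H^{s-1}}+\|\mathring\phi\|_{H^s}+\|\mathring\pi-\sqrt6\|_{H^{s-1}}.$$

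### 1.4. Ideas behind the proof

1. **(Gauge)** We modify the conformal wave gauge of Beyer and Oliynyk [BO]. They use the scalar field as time, which would cost us a derivative. We use an independent harmonic time. Components are taken in the Killing frame used in [Sp].
2. **(Damping)** The linearized system is triangular. Each block is damped at the rate $t^{1/2}$ at frequencies well above $1/t$, and this yields the half derivative.
3. **(Sup-norm estimates)** We apply [ST] on boxes slightly smaller than the particle horizon and square-sum the resulting Strichartz estimates. A related use of [ST] on short time intervals occurs in [AIT]. Low frequencies are controlled by transport equations, as in [RS2, Sp].
4. **(Instability)** Near a point of the singularity, FLRW is modeled on the member $k^2=1/3$ of Christodoulou's self-similar family [C3]. A small change of this parameter, sustained over many scales, costs little in $H^2$ but multiplies the blue-shift by an unbounded factor. We exploit this with a thin ingoing shell, in the spirit of [C2, C4]. For regularity thresholds at self-similar naked singularities, see [JL, SZ].

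### 1.5. Paper outline

Sections 2 and 3 set up the equations. Sections 4–7 prove the a priori estimates for $s>2$. Section 8, which is independent of them, constructs the counterexample. Section 9 states and proves the main theorem.

### 1.6. Notation and conventions

In Sections 2–7, $s=2+\sigma$, and we may assume $0<\sigma\le1/4$. We put $\alpha=\sigma/16$. The small parameters
$$\vartheta\gg\kappa\gg\delta\gg\varepsilon\gg t_0\gg\mathcal D_s$$
are chosen in this order, each small in terms of $\sigma$ and its predecessors. The time $t_0$ is a power of $2$.

Constants $C_0$ are absolute. Constants $C$ may depend on $\sigma,\vartheta,\kappa,\delta$. Constants implicit in $\lesssim$ may also depend on $\varepsilon$, but not on $t_0$ or on the solution unless we say so. The norms $\|\cdot\|_p$ are those of $L^p(\mathbb S^3,\gamma)$.

## 2. Geometry of $\mathbb S^3$

Identify $\mathbb S^3$ with $SU(2)$. Let $Z_1,Z_2,Z_3$ be a left-invariant orthonormal frame, and put $Z_0=\partial_t$ and $\nabla f=(Z_Af)_{A=1,2,3}$. We identify tensors with their components in this frame.

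Let $P_\lambda$, $\lambda=1,2,4,\dots$, be a Littlewood–Paley decomposition for $\sqrt{1-\Delta}$, with $P_\lambda1=0$ for $\lambda\ge2$. These operators commute with the $Z_\mu$, and
$$P_\lambda f(x)=\int \mathsf K_\lambda(z)f(xz)\,dz,\qquad |\mathsf K_\lambda(z)|\lesssim\lambda^3(1+\lambda|z|)^{-10},\tag{2.1}$$
where $|z|$ is the distance to the identity. Bernstein's inequalities hold. A product of spherical harmonics of degrees $l$ and $l'$ contains only degrees between $|l-l'|$ and $l+l'$, so the usual rules for frequency interactions hold too.

## 3. The Einstein-scalar field equations in a conformal wave gauge

### 3.1. The gauge

For $0<t\le1$ write
$$\mathbf g=t\,g,\qquad\phi=c\log t+\psi.$$
Let $N,\beta,h$ be the lapse, shift and spatial metric of $g$. We require the identity map from $g$ to $-dt^2+\gamma$ to be a wave map. In particular $\Box_gt=0$, which is equivalent to $\Box_{\mathbf g}\log t=0$. With $t=\tan\eta$, the FLRW solution is in this gauge and has
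$$\psi=\beta=0,\qquad h=2(1+t^2)^{-1}\gamma,\qquad N^2=2(1+t^2)^{-3}.$$

The conformal transformation law turns (1.1) into
$$\mathrm{Ric}[g]=t^{-1}\mathrm{Hess}_g\,t+ct^{-1}(dt\otimes d\psi+d\psi\otimes dt)+d\psi\otimes d\psi,\qquad \Box_g\psi=-t^{-1}g^{-1}(dt,d\psi).\tag{3.1}$$
The standard wave map reduction makes this a system of quasilinear wave equations. At $t=1$ we take $N=1/2$ and $\beta=0$, and determine their time derivatives from the gauge condition. The resulting data are $O(\mathcal D_s)$-close to the FLRW ones in $H^s\times H^{s-1}$. As usual, (1.3) and the Bianchi identity propagate the gauge condition.

Apply the Gram–Schmidt process for $g$ to $(Z_1,Z_2,Z_3,Z_0)$. This gives an orthonormal frame $e_a=E_a^\mu Z_\mu$ with $e_0=N^{-1}(\partial_t-\beta)$. A *coefficient*, written $\mathsf a$, is a polynomial in $t$ and the entries of $E$ and $E^{-1}$.

The matrix $E$ is triangular. Differentiating $g(e_a,e_b)=\mathrm{const}$ therefore gives
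$$dE=\ell\big(dg(e_\cdot,e_\cdot)\big)E\tag{3.2}$$
for a fixed linear map $\ell$. So the derivative of a coefficient with respect to $g$ is a coefficient, of degree larger by at most two.

Put
$$u=(g_{\mu\nu},\psi),\qquad W=(tZ_\mu u)_{\mu=0}^3,\qquad U=(u,W),\qquad \mathcal L=t^2N^2g^{\mu\nu}Z_\mu Z_\nu.$$
Note that $\mathcal Lu=-t^2\partial_t^2u+t\mathsf a\nabla W$. The reduced system is
$$\mathcal Lu=\mathcal N(U)+t\mathsf a\,(1+W),\tag{3.3}$$
where the last term is schematic and
$$\begin{aligned}
\mathcal N_{\mu\nu}&=tN^2\big\{g^{0\lambda}(Z_\mu g_{\lambda\nu}+Z_\nu g_{\lambda\mu}-Z_\lambda g_{\mu\nu})-2c(\delta^0_\mu Z_\nu\psi+\delta^0_\nu Z_\mu\psi)\big\}+N^2Q_{\mu\nu},\\
\mathcal N_\psi&=-tN^2g^{0\lambda}Z_\lambda\psi.
\end{aligned}$$
Here $Q$ is a fixed linear combination of $g$-contractions of $W\otimes W$.

Finally, set
$$D_a=tNe_a,\qquad V_{cab}=(D_cg_{\mu\nu})E_a^\mu E_b^\nu,\qquad V_{c\psi}=D_c\psi.$$
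Thus $D_0=t(\partial_t-\beta)$. Indices $I,J$ refer to $e_1,e_2,e_3$.

### 3.2. The transport equations

Define
$$K=(K^\sharp,\Pi)=\big(\tfrac12h^{-1}\mathrm{Lie}_{D_0}h,\ D_0\psi\big),\qquad\mathcal U=(h,h^{-1},N,N^{-1},\beta,\psi).$$

**Proposition 3.1.** *Modulo terms of the form $t\mathsf a(1+\nabla u)$,*
$$t\partial_th=2hK^\sharp,\quad t\partial_th^{-1}=-2K^\sharp h^{-1},\quad t\partial_tN^{\pm1}=\pm N^{\pm1}\operatorname{tr}K^\sharp,\quad t\partial_t\beta=0,\quad t\partial_t\psi=\Pi.\tag{3.4}$$
*Moreover $K=\mathsf a(W+t)$, and*
$$|V|\le C_0|K|+t|\mathsf a|(1+|\nabla u|),\tag{3.5}$$
$$t\partial_tK=t\nabla\big(\mathsf a(W+t)\big)+\mathsf a\,(t\nabla u+t)(W+t).\tag{3.6}$$
*The coefficients in (3.4) and (3.6) are polynomials in $\mathcal U$.*

*Proof.* The components $V_{Iab}$ and $V_{I\psi}$ are of the stated error form. Modulo such terms, the gauge condition reads $V_{00I}=0$ and $V_{000}=-\sum_IV_{0II}$, and we have $V_{0IJ}=2K_{IJ}$. This gives (3.4). It also gives (3.5), because $K^\sharp$ is $h$-symmetric, so that $\sum K_{IJ}^2=\operatorname{tr}(K^\sharp)^2\le|K^\sharp|^2$.

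In the time $T=\log t$, the metric $\mathbf g$ has lapse $n=t^{3/2}N$ and Weingarten map $k=n^{-1}(\frac12\mathrm{Id}+K^\sharp)$. Harmonicity of $T$ means $D_0n=n^2\operatorname{tr}k$. Hence the ADM equations and the wave equation become
$$\mathrm{Lie}_{D_0}K^\sharp=t^2h^{-1}\big(N\,\mathrm{Hess}_hN-N^2\mathrm{Ric}[h]+N^2\nabla\psi\otimes\nabla\psi\big),\qquad D_0\Pi=t^2N\operatorname{div}_h(N\nabla\psi).\tag{3.7}$$
Writing the second-order terms and $\beta\cdot\nabla K$ in divergence form gives (3.6). ∎

### 3.3. The linearized equations

Suppose that $\dot U=(\dot u,tZ\dot u)$ satisfies
$$\mathcal L\dot u=d\mathcal N(U)\dot U+f.\tag{3.8}$$
Let $y$, $v_c$ and $\hat f$ denote the components of $\dot u$, $D_c\dot u$ and $f$ in the frame $e_a$. Let $q=|V|+|V|^2+t|\mathsf a|(1+|\nabla u|)$.

**Proposition 3.2.** *We have $D_cy=v_c+O(q)y$ and*
$$D_0v_0=\sum_ID_Iv_I+Bv+O(q)(v,y)-\hat f,\qquad D_0v_I=D_Iv_0+v_I+O(q)v,\tag{3.9}$$
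*where*
$$(Bv)_\psi=0,\qquad(Bv)_{ab}=v_{a0b}+v_{b0a}+2c(\delta_a^0v_{b\psi}+\delta_b^0v_{a\psi}).$$
*Number the blocks $\psi,\ 00,\ 0I,\ IJ$ by $i=0,1,2,3$. Then $(Bv)^{(i)}=b_iv_0^{(i)}$ plus a combination of earlier blocks, with $(b_0,b_1,b_2,b_3)=(0,2,1,0)$.*

*Proof.* By (3.2), $D_cE=O(V)E$ and $D_c\log N=O(V)$. Also $D_0t=t$ and $D_It=0$. Hence
$$\mathcal L=-D_0^2+\sum_ID_I^2+D_0+O(V)D,\qquad[D_0,D_I]=D_I+O(q)D.$$
Since $g^{0\lambda}=-N^{-1}E_0^\lambda$, the part of $\mathcal N$ that is linear in $W$ has frame components $V_0-BV$. Each term of $\mathcal N$ is a $g$-contraction of two factors taken from $\{W,dt\}$, divided by $g^{-1}(dt,dt)$. So the frame components of $d\mathcal N(U)\dot U$ are
$$v_0-Bv+O(|V|)v+O(|V|+|V|^2)y.\qquad∎$$

## 4. Local theory, norms and bootstrap assumptions

### 4.1. The Smith–Tataru theorem

We use the following result of [ST]. It applies to vector-valued unknowns with scalar principal part; see [AIT, §1.2].

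**Theorem 4.1 (Smith–Tataru).** *Let $2<s'<3$. On $\mathbb R^{1+3}$ consider*
$$\mathfrak g^{\mu\nu}(u)\partial_\mu\partial_\nu u=\mathfrak q^{\mu\nu}(u)\partial_\mu u\,\partial_\nu u,$$
*where $\mathfrak g$ is Lorentzian, $\mathfrak g^{00}=-1$, and $\mathfrak g,\mathfrak g^{-1},\mathfrak q$ are bounded with all derivatives. For each $R$ there are $T_*$ and $C_*$, depending on $R$, $s'$ and these bounds, with the following property. Smooth data of norm at most $R$ in $H^{s'}\times H^{s'-1}$ have a smooth solution on $[-T_*,T_*]$, and*
$$\|u\|_S:=\|u\|_{L^\infty H^{s'}}+\|\partial u\|_{L^\infty H^{s'-1}}+\|\partial u\|_{L^2L^\infty}\le C_*.$$
*Solutions of $\mathfrak g^{\mu\nu}(u)\partial_\mu\partial_\nu v=0$ satisfy $\|v\|_S\le C_*\|(v,\partial_0v)\|_{H^{s'}\times H^{s'-1}}$, where the right side may be evaluated at any time in the interval.*

We use four routine extensions.

- Duhamel's formula allows a source in $L^1H^{s'-1}$ in the linear estimate.
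- Finite speed of propagation localizes the theorem to truncated cones.
- Since $\partial u\in L^2L^\infty$, for small $T_*$ only the values of $\mathfrak g,\mathfrak q$ near the range of the data matter.
- Locally, the coefficients may depend on the coordinates $y^\mu$, and terms of lower degree in $\partial u$ are allowed. To see this, adjoin unknowns $z^\mu$ that solve the homogeneous equation and have the data of $y^\mu$ on a large ball, and insert factors $\partial_0z^0=1$.

**Lemma 4.2 (Cauchy stability).** *Fix $t_0$. For small $\mathcal D_s$ the solution is smooth on $[t_0,1]$. As $\mathcal D_s\to0$, it tends to the FLRW solution there in the norm $S$ with $s'=s$.*

*Proof.* The difference from the FLRW solution solves a system of the above type, whose right side vanishes when the difference does. By the Moser inequalities, the $H^{s-1}$ norm of the right side is bounded by a multiple of $1+\|\partial u\|_\infty$ times the $H^s\times H^{s-1}$ norm of the difference. Apply the linear estimate and Gronwall's inequality in finitely many charts and time steps. ∎

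### 4.2. Bootstrap assumptions

Define
$$w_\lambda(t)=\lambda^{-3/2-\sigma}(1+\lambda t)^{1/2},\qquad\|f\|_X=\sup_\lambda w_\lambda^{-1}\|P_\lambda f\|_2.$$
This norm measures $s-1$ derivatives at frequencies above $1/t$, and $s-\frac12$ derivatives below. For $\mu\ge\lambda$,
$$(\lambda/\mu)^{3/2+\sigma}\le w_\mu/w_\lambda\le(\lambda/\mu)^{1+\sigma}.\tag{4.1}$$
By Lemma 4.2, $\|U(t_0)\|_X\lesssim1$.

Suppose the solution is smooth on $(t_b,t_0]$. Let $I_j=(2^{-j-1},2^{-j}]\cap(t_b,t_0]$, equipped with the measure $dt/t$, and put $\nu=2^j$ on $I_j$. We write $F=O_2(t^p)$ if $\|F\|_{L^2(I_j)}\lesssim2^{-jp}$ for all $j$. Our bootstrap assumptions are
$$\|U(t)\|_X\le t^{-\kappa},\tag{B1}$$
$$\|V\|_{L^2(I_j)L^\infty}\le\varepsilon\quad\text{for all }j.\tag{B2}$$
They hold when $t_b$ is close to $t_0$. We put $m_0=1+\|V\|_\infty$, so that $m_0=O_2(1)$.

## 5. Preliminary inequalities and weak sup-norm estimates

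Integrate (3.2) and $D_0\psi=V_{0\psi}$ along $D_0$. By (B2),
$$|\mathsf a|+|u|\lesssim t^{-C\varepsilon},\qquad|W|\lesssim t^{-C\varepsilon}m_0.\tag{5.1}$$
For $p\ge1$, the $p$-th derivatives of a coefficient with respect to $g$ are $\lesssim_p t^{-Cp\varepsilon}$.

Taylor's estimates for a coefficient hold between any two values of $g$ at time $t$, with constants $\lesssim t^{-C\varepsilon}$. Indeed, if the two values differ by less than a small multiple of $t^{C\varepsilon}$, then the segment joining them obeys (5.1). Otherwise the estimates are trivial.

By (B1), Bernstein's inequality, and $\|P_\lambda u\|_2\lesssim(\lambda t)^{-1}\|P_\lambda W\|_2$ for $\lambda>\nu$,
$$\|u\|_{C^\sigma}+\|P_{\le\nu}W\|_{C^\sigma}\lesssim t^{-\kappa},\qquad\|t\nabla P_{\le\nu}u\|_\infty\lesssim t^{\sigma-\kappa}.\tag{5.2}$$

**Lemma 5.1 (The frequency-localized equations).** *Fix $t$ and a number $m\ge m_0$. Let either $\Omega_\lambda=1$ or $\Omega_\lambda=\lambda^{-\alpha}+t^\alpha$. Assume that*
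$$\|P_\lambda u\|_\infty+m^{-1}\|P_\lambda W\|_\infty+m^{-1}\|t\nabla u\|_\infty\lesssim t^{-C\varepsilon}\Omega_\lambda\quad\text{for all }\lambda;\tag{5.3}$$
*this is automatic when $\Omega_\lambda=1$. Let $F(U)$ be a polynomial of degree $k\le2$ in $W$ with coefficients $\mathsf a$. Then for $\lambda\ge2$,*
$$\|P_\lambda F(U)-dF(U)P_\lambda U\|_2\lesssim t^{-C\varepsilon}m^k\Omega_\lambda w_\lambda\|U\|_X.\tag{5.4}$$
*Moreover, $P_\lambda u$ solves (3.8) with*
$$\|f\|_2\lesssim t^{-C\varepsilon}m^2\Omega_\lambda w_\lambda\|U\|_X.\tag{5.5}$$

*Proof.* Let $\hat U=(u,W/m)$. The kernel $\mathsf K_\lambda$ has mean zero. By (2.1) and Taylor's formula, the left side of (5.4) is therefore
$$\lesssim t^{-C\varepsilon}m^k\int|\mathsf K_\lambda(z)|\,\|\hat U(\cdot\,z)-\hat U\|_4^2\,dz.$$
Interpolating between $L^2$ and $L^\infty$ gives $\|P_\mu\hat U\|_4^2\lesssim t^{-C\varepsilon}\Omega_\mu w_\mu\|U\|_X$. Using (4.1) and $\frac32+\sigma+\alpha<2$, we obtain
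$$\|\hat U(\cdot\,z)-\hat U\|_4\lesssim\sum_\mu\min(1,\mu|z|)\|P_\mu\hat U\|_4\lesssim(1+\lambda|z|)\big(t^{-C\varepsilon}\Omega_\lambda w_\lambda\|U\|_X\big)^{1/2}.$$
This proves (5.4). In particular,
$$\|P_\lambda F(U)\|_2\lesssim t^{-C\varepsilon}m^kw_\lambda\|U\|_X.\tag{5.6}$$

These two estimates handle the right side of (3.3). It remains to bound $[P_\lambda,b]\nabla W$, where $b=t\mathsf a$. Split $W$ into frequencies $\mu\le\lambda/16$, $\mu\sim\lambda$ and $\mu>16\lambda$. In the first range only frequencies $\sim\lambda$ of $b$ contribute. In the second we use (2.1). In the third only frequencies $\sim\mu$ of $b$ contribute. The result is
$$\|[P_\lambda,b]\nabla W\|_2\lesssim\lambda^{-1}\|P_{\sim\lambda}\nabla b\|_2\|\nabla P_{\le\lambda/16}W\|_\infty+\|\nabla b\|_\infty\sum_{\mu>\lambda/16}\|P_\mu W\|_2.$$
Since $\nabla b=\mathsf a\,t\nabla u$, the bounds (5.3) and (5.6) give (5.5). ∎

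## 6. Strong sup-norm estimates

### 6.1. High frequencies

**Proposition 6.1.** *The function $\rho=t^{\sigma/2}+\|P_{>\nu}W\|_\infty+\|t\nabla u\|_\infty$ satisfies $\rho=O_2(t^{\sigma/2})$.*

*Proof.* By (5.2), it suffices to estimate $tZv$ on $I_j$, where $v=P_{>\nu}u$. Let $s'=2+\sigma/2$, and let $H^k_t$ denote the Sobolev spaces of the dilated metric $t^{-2}\gamma$.

*Step 1: global bounds.* For $\lambda\ge\nu$ we have $w_\lambda\approx t^{3/2+\sigma}(\lambda t)^{-1-\sigma}$. So (B1) gives
$$\|v\|_{H_t^{s'}}+\|tZv\|_{H_t^{s'-1}}\lesssim t^{\sigma-\kappa}.\tag{6.1}$$
Summing Lemma 5.1, with $\Omega_\lambda=1$, over $\lambda>\nu$ gives $\|\mathcal Lv\|_2\lesssim t^{-\kappa-C\varepsilon}m_0^2w_\nu$. For $\lambda\ge64\nu$,
$$P_\lambda\mathcal Lv=P_\lambda\mathcal Lu-P_\lambda\big((P_{\sim\lambda}\mathsf a)\,t\nabla P_{\le\nu}W\big).$$
By (5.6), this has $L^2$ norm $\lesssim t^{-\kappa-C\varepsilon}m_0^2w_\lambda$. Hence
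$$\|\mathcal Lv\|_{H_t^{s'-1}}\lesssim t^{\sigma-\kappa-C\varepsilon}m_0^2.\tag{6.2}$$

*Step 2: one box.* Fix $(t_1,x_1)\in I_j\times\mathbb S^3$. Choose coordinates $y^a$ centered at this point that are affine in $t$ and in $\gamma$-normal coordinates, and that satisfy $\partial_{y^a}=t_1^\vartheta D_a$ at $y=0$. Then $t=t_1+t_1^{1+\vartheta}y^0$, and a constant multiple of $g$ equals the Minkowski metric at $y=0$. Let $\tilde u$ consist of the $y$-components of this multiple and of $\psi$, minus their values at $y=0$.

The reduced system is covariant, and it is invariant under constant rescalings of $g$. By (5.1), on $\{|y|<3\}$ the $y$-components of $dt/t$, and the Christoffel symbols of $-dt^2+\gamma$, are uniformly bounded with all derivatives. So $\tilde u$ solves a system covered by Subsection 4.1, with uniform bounds on its coefficients.

The derivative $\partial_y\tilde u$ is a linear combination of components of $U$, with smooth coefficients of size $t^{\vartheta-C\varepsilon}$. Split $U$ at frequency $\nu$ and use (5.2) and (6.1). At $y^0=0$ this gives
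$$\|\partial_y\tilde u\|_{H^{s'-1}(|y|<3)}\lesssim t^{\vartheta-C\varepsilon}\big(t^{-\kappa}+t^{\sigma-\kappa-3\vartheta/2}\big)\ll1.$$
Since $\tilde u(0)=0$, the data for $\tilde u$ are small. Thus Theorem 4.1 applies with uniform constants.

We apply its linear estimate to the components of $v$. The operator $(t_1^{1+\vartheta}/t)^2\mathcal L$ differs from its principal part in the $y$-coordinates by first-order terms. Their coefficients are bounded in $H^{s'}$, so Gronwall's inequality absorbs them.

Let $J\subset I_j$ be an interval of length at most $t_1^{1+2\vartheta}$ that ends at $t_1$. The set $J\times B(x_1,t_1^{1+2\vartheta})$ lies in $\{|y|\lesssim t^{\vartheta-C\varepsilon}\}$, while $\{|y|<3\}$ projects into $B=B(x_1,t_1)$. Changing variables back, we find
$$\|tZv\|_{L^2(J)L^\infty(B(x_1,t_1^{1+2\vartheta}))}\lesssim t^{-C_0\vartheta}\Big(\|(v,tZv)(t_1)\|_{H_t^{s'}\times H_t^{s'-1}(B)}+\|\mathcal Lv\|_{L^1(J)H_t^{s'-1}(B)}\Big).$$

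*Step 3: summation.* Let $x_1$ run over a maximal $t_1^{1+2\vartheta}$-separated set. The balls $B$ have overlap $\lesssim t^{-6\vartheta}$. Square and sum the last estimate, using Minkowski's inequality for the source term. Then cover $I_j$ by $\lesssim t^{-2\vartheta}$ intervals $J$. By (6.1), (6.2) and $m_0=O_2(1)$,
$$\|tZv\|_\infty=O_2\big(t^{\sigma-\kappa-C\varepsilon-C_0\vartheta}\big).$$
The exponent exceeds $\sigma/2$. ∎

### 6.2. Low frequencies

Let $\bar K=e^{t\Delta}K$, where the heat semigroup acts on components. This is an average of $K$ at scale $t^{1/2}$.

**Proposition 6.2.** *For $t_b<t\le t'\le t_0$,*
$$\|K-\bar K\|_\infty=O_2(t^{\sigma/4}),\qquad\|\bar K(t)-\bar K(t')\|_\infty\lesssim t'^{\,\sigma/4},\qquad\|\bar K\|_\infty\lesssim t_0^{\sigma/4}.\tag{6.3}$$
*Consequently (B2) holds with $\varepsilon/2$ in place of $\varepsilon$. Moreover,*
$$\|U\|_2\lesssim t^{-C\varepsilon}.\tag{6.4}$$

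*Proof.* By $K=\mathsf a(W+t)$ and (5.2), the values of $K$ at two points at distance $\varrho$ differ by $\lesssim t^{-C\varepsilon}(\rho+m_0t^{-\kappa}\varrho^\sigma)$. Therefore
$$\|K-\bar K\|_\infty+\|t\Delta e^{t\Delta}K\|_\infty\lesssim t^{-C\varepsilon}(\rho+m_0t^{\sigma/2-\kappa}).$$
By (3.6),
$$\|e^{t\Delta}t\partial_tK\|_\infty\lesssim t^{-C\varepsilon}m_0(t^{1/2}+\rho).$$
The first two bounds in (6.3) now follow from Proposition 6.1 and the Cauchy–Schwarz inequality on each $I_j$. The third follows because $\bar K(t_0)=O(t_0^2)$ by Lemma 4.2.

By (3.5), $\|V\|_{L^2(I_j)L^\infty}\lesssim t_0^{\sigma/4}$. This improves (B2).

Finally, (B1) and (5.2) give $\|K(\cdot\,z)-K\|_2\lesssim t^{-2\kappa-C\varepsilon}|z|^\sigma$. Hence $\|K-\bar K\|_2\lesssim1$ at every time. Also $\|t\nabla u\|_2\lesssim t^{1-\kappa}$. So (3.5) implies (6.4). ∎

The loss $t^{-\kappa}$ in (5.2) is too large for the energy estimates. We now reduce it. From now on,
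$$m=m_0+t^{-\sigma/4}\big(\rho+\|K-\bar K\|_\infty\big)=O_2(1).$$

**Corollary 6.3.** *The bound (5.3) holds with $\Omega_\lambda=\lambda^{-\alpha}+t^\alpha$.*

*Proof.* Let $[f]$ denote the difference of the values of $f$ at two fixed points at distance $\varrho\le1$. We claim that
$$|[\bar K]|\lesssim\varrho^\alpha,\qquad|[\mathcal U]|\lesssim t^{-C\varepsilon}\varrho^\alpha.\tag{6.5}$$
Put $t'=\min(t_0,\varrho^{1/4})$. If $t\ge\varrho^{1/4}$, then both differences are $\lesssim\varrho^{\sigma/2}$, by (5.2) and
$$\|\nabla\bar K\|_\infty\lesssim t^{-5/4}\|K\|_2\lesssim t^{-2}.$$
The same holds at $t=t_0$ by Lemma 4.2.

For $t\le t'$, the claim for $\bar K$ follows from (6.3), since $t'^{\,\sigma/4}\le\varrho^\alpha$. By (3.4),
$$|t\partial_t[\mathcal U]|\le C_0\|K\|_\infty|[\mathcal U]|+O\big(t^{-C\varepsilon}(\varrho^\alpha+t^{\sigma/4}m)\big).$$
We have $\|K\|_{L^1(I_j)L^\infty}\le\varepsilon$. Gronwall's inequality from time $t'$ therefore proves (6.5), with a logarithm absorbed in $t^{-C\varepsilon}$.

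By (3.4), $W=\mathsf a\bar K+O(t^{\sigma/4-C\varepsilon}m)$. Also $\|t\nabla u\|_\infty\le t^{\sigma/4}m$. These facts and (6.5) give (5.3). ∎

## 7. Energy estimates and improvement of the bootstrap assumptions

### 7.1. The fundamental energy inequality

**Proposition 7.1.** *Solutions of (3.8) satisfy*
$$\|\dot U(t)\|_2\lesssim t^{-C_0\delta}\Big(\|\dot U(t_0)\|_2+\int_t^{t_0}\|f(t')\|_2\frac{dt'}{t'}\Big).\tag{7.1}$$
*If $\dot u=P_\lambda u$, then (7.1) remains true when each norm is divided by the value of $w_\lambda$ at the same time.*

*Proof.* Weight block $i$ of Proposition 3.2 by $\delta^{2i}$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the resulting $L^2$ inner product and norm. Put
$$\mathcal E=\|v\|^2+\delta^2\|y\|^2.$$
This is comparable to $\|\dot U\|_2^2$ up to factors $t^{\pm C\varepsilon}$.

The spatial parts of the $D_a$ have $\gamma$-divergence $O(q)$. The weights make the off-diagonal part of $B$ of size $O(\delta)$. Integrating by parts in (3.9), we get
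$$t\partial_t\mathcal E\ge2\langle b_\bullet v_0,v_0\rangle+2\sum_I\|v_I\|^2-(C_0\delta+C\|q\|_\infty)\mathcal E-C_0\mathcal E^{1/2}\|\hat f\|,\tag{7.2}$$
where $b_\bullet\ge0$ multiplies block $i$ by $b_i$. By (B2) and Proposition 6.1, $\|q\|_{L^1(I_j)L^\infty}\le C\varepsilon$. Dropping the first two terms and integrating toward $t=0$ proves (7.1).

Now let $\dot u=P_\lambda u$, and suppose $t\ge t_\lambda:=\lambda^{-1/(1+\delta)}$. Then
$$\|y\|\lesssim t^{-C\varepsilon}(\lambda t)^{-1}\|v\|\le t^{\delta-C\varepsilon}\|v\|.$$
For small $t_0$ this implies $\|y\|\le\delta\|v\|$. By Proposition 3.2,
$$t\partial_t\langle y,v_0\rangle=\|v_0\|^2-\sum_I\|v_I\|^2,$$
up to errors of the form appearing in (7.2). Hence $\mathcal E'=\mathcal E+\langle y,v_0\rangle$ is comparable to $\mathcal E$ and satisfies
$$t\partial_t\mathcal E'\ge(1-C_0\delta-C\|q\|_\infty)\mathcal E'-C_0\mathcal E'^{1/2}\|\hat f\|.$$

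We use $\mathcal E'$ for $t\ge t_\lambda$ and $\mathcal E$ for $t\le t_\lambda$. The contribution of a time $t'$ to an earlier time $t$ then gains the factor
$$\Big(\frac{\max(t,t_\lambda)}{\max(t',t_\lambda)}\Big)^{1/2}\lesssim t^{-\delta/2}\,\frac{w_\lambda(t)}{w_\lambda(t')}.$$
Here we used $\lambda^{-1}\le t_\lambda=\lambda^{-1}t_\lambda^{-\delta}$. ∎

### 7.2. Existence up to the singularity

**Corollary 7.2.** *The solution is smooth on $(0,1]\times\mathbb S^3$, and the preceding estimates hold with $t_b=0$.*

*Proof.* Fix $t$. If $\lambda\le t^{-\kappa/4}$, then (6.4) gives $w_\lambda^{-1}\|P_\lambda U\|_2\lesssim t^{-\kappa/2-C\varepsilon}$.

If $\lambda>t^{-\kappa/4}$, then $\Omega_\lambda\lesssim t'^{\,\alpha\kappa/4}$ at all times $t'\ge t$. So (5.5), Corollary 6.3 and Proposition 7.1 give
$$w_\lambda^{-1}\|P_\lambda U\|_2\lesssim t^{-C_0\delta}\Big(1+\int_t^{t_0}t'^{\,\alpha\kappa/4-\kappa-C\varepsilon}m^2\frac{dt'}{t'}\Big)\lesssim t^{-\kappa+\alpha\kappa/8}.$$
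For small $t_0$ this improves (B1). Proposition 6.2 improved (B2).

By the classical energy estimates, a smooth solution continues as long as $E$ and $E^{-1}$ stay bounded and $Zu\in L^2L^\infty$. A continuity argument finishes the proof. ∎

### 7.3. Higher derivatives

In this subsection implicit constants may depend on $k$, on $t_0$ and on the data. The small parameters do not depend on $k$.

**Lemma 7.3.** *For every $k\ge1$, $\|U\|_{H^k}\lesssim t^{-3k\kappa}$.*

*Proof.* Differentiate (3.3) along $k$ right-invariant vector fields; these commute with the $Z_\mu$. We obtain (3.8), with $f$ bounded by $t^{-C\varepsilon}m\rho|\nabla^kU|$ and by terms
$$t^{-Cp\varepsilon}m^2\prod_{l=1}^p|\nabla^{i_l}\hat U|,\qquad p\ge2,\quad i_l\ge1,\quad\sum_li_l=k,$$
where $\hat U=(u,W/m)$.

Let $\Xi=\|U\|_{H^k}+t^{-2k\kappa}$ and $\chi=t^{\alpha\kappa-C\varepsilon}$. The proof of Corollary 6.3 shows that the part of $\hat U$ with frequency above $t^{-\kappa}$ is $O(\chi)$ in $L^\infty$. Apply the Gagliardo–Nirenberg inequality to this part and Bernstein's inequality to the rest:
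$$\|\nabla^i\hat U\|_{2k/i}\lesssim\chi^{1-i/k}\|U\|_{H^k}^{i/k}+t^{-i\kappa-C\varepsilon}\lesssim\chi^{1-i/k}\,\Xi^{i/k}.$$
Each product therefore has $L^2$ norm $\lesssim t^{-Cp\varepsilon}\chi^{p-1}m^2\Xi$.

Since $p\le2(p-1)$, one choice of $\varepsilon$ gives $\|f\|_2\lesssim t^{\alpha\kappa/2}m^2\Xi$ for all $k$. Now use (7.1), (6.4) and Gronwall's inequality for $t^{C_0\delta}\|U\|_{H^k}$. ∎

**Proposition 7.4.** *As $t\to0$, $K$ converges in every $C^k$ to a smooth limit $K_0$. Also $\beta$ is bounded in every $C^k$, and $\|\mathcal U\|_{C^k}\lesssim t^{-7\kappa}$.*

*Proof.* By Lemma 7.3 and the chain rule, $\|(\mathcal U,K)\|_{C^l}\lesssim t^{-C_0\kappa(l+1)}$ for all $l$. We prove by induction that $\|(\mathcal U,K)\|_{C^k}\lesssim t^{-7\kappa}$. For $k=0$ this follows from Lemma 7.3 and (5.1).

Assume it for $k$. Interpolation with $l=2k+4$ gives $\|(\mathcal U,K)\|_{C^{k+3}}\lesssim t^{-C_0\kappa}$, with $C_0$ independent of $k$. So the right side of (3.6) and the errors in (3.4) are $O(t^{1/2})$ in $C^{k+1}$. Thus $K=K_0+O(t^{1/2})$ in $C^{k+1}$.

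By (6.3), $|K_0|\le\varepsilon$. Hence $\|t^{\pm2K_0^\sharp}\|_{C^{k+1}}\lesssim t^{-C_0\varepsilon}|\log t|^{k+1}$. Then (3.4) shows that
$$ht^{-2K_0^\sharp},\qquad t^{2K_0^\sharp}h^{-1},\qquad(Nt^{-\operatorname{tr}K_0^\sharp})^{\pm1},\qquad\beta,\qquad\psi-\Pi_0\log t\tag{7.3}$$
converge in $C^{k+1}$. This closes the induction. ∎

## 8. Instability under perturbations that are small in $H^2$

The notation of this section is independent of Sections 2–7, and implicit constants are absolute. We reverse the time orientation, so that $\eta=0$ lies to the future. All solutions are spherically symmetric about the pole $\chi=0$, where $\gamma=d\chi^2+\sin^2\chi\,g_{\mathbb S^2}$.

### 8.1. The equations in Bondi coordinates

Write
$$\mathbf g=-G^2F\,dv^2+2G\,dv\,dr+r^2g_{\mathbb S^2}.$$
The future ingoing and outgoing null directions are $-\partial_r$ and $D=\partial_v+\frac12GF\partial_r$. Put $Y=r\partial_r\phi$, $\theta=rD\phi$ and $M=-rGF$. The field equations (compare [C1]) are
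$$r\partial_r\log G=\tfrac12Y^2,\qquad\partial_rM=-G,\qquad\partial_r\theta=\frac{MY}{2r^2},\tag{8.1}$$
$$D(r^2)=-M,\qquad DY=-\frac\theta r-\frac{(rG+M)Y}{2r^2},\qquad D\Big(r+\frac MG\Big)=\frac{\theta^2}G.\tag{8.2}$$

In double null coordinates, $\mathbf g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$, and the triple $\Phi=(r,\log\Omega,\phi)$ solves the semilinear system
$$(r^2)_{uv}=-\tfrac12\Omega^2,\qquad r\phi_{uv}=-r_u\phi_v-r_v\phi_u,\qquad(\log\Omega)_{uv}=\frac{\Omega^2+4r_ur_v}{4r^2}-\tfrac12\phi_u\phi_v.\tag{8.3}$$
In particular, a smooth solution continues as long as $r^{\pm1},G^{\pm1},M,Y,\theta$ stay bounded.

Where $M\ne0$, let $X=-2r\theta/M$. Then $|d\phi|^2=XYF/r^2$. The quotient metric satisfies $\Box r=(1-F)/r$ and has Gauss curvature $\mathsf k=(1-F)/r^2+\frac12|d\phi|^2$. The general formula $|\mathbf{Weyl}|^2=\frac43\big(\mathsf k+(1-F)/r^2+\Box r/r\big)^2$ therefore gives
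$$|\mathbf{Ric}|^2=\frac{(XYF)^2}{r^4},\qquad|\mathbf{Weyl}|^2=\frac4{3r^4}\Big(3(1-F)+\tfrac12XYF\Big)^2.\tag{8.4}$$

We also use the scale-invariant quantities
$$\hat D=\frac rGD,\qquad x=\frac\theta G,\qquad z=\hat Dx,\qquad w=r\partial_rY.$$
They satisfy
$$\begin{gathered}
r\partial_rF=1-F-\tfrac12FY^2,\qquad r\partial_rx=-\tfrac12(FY+xY^2),\\
\hat D\log r=\tfrac12F,\qquad\hat D\phi=x,\qquad\hat DY=-x-\tfrac12Y(1-F),\qquad\hat DF=\tfrac12F(1-F)-x^2.
\end{gathered}\tag{8.5}$$
Since $[r\partial_r,\hat D]=(1-\frac12Y^2)\hat D+(\frac12-F)r\partial_r$, we also have
$$r\partial_rz=(1-Y^2)z+p_1,\qquad\hat Dw=p_2w+p_3,\tag{8.6}$$
where the $p_i$ are polynomials in $(x,Y,F)$.

The spatially flat FLRW solution is $\eta(-d\eta^2+d\chi^2+\chi^2g_{\mathbb S^2})$, $\phi=c\log\eta$. With $\xi=\chi/\eta$, it has
$$F=1-\frac{\xi^2}4,\qquad Y=\frac{2c\xi}{\xi+2},\qquad x=-\frac{c\xi(\xi+2)}4.$$
On this solution, $Y,x,z$ are thus smooth functions $Y_*,x_*,z_*$ of $F\in(0,1)$. On the cone $\xi=1$ we have $F=3/4$ and $Y=\bar Y:=\sqrt{2/3}$.

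For a general solution put
$$d=\big(Y-Y_*(F),\,x-x_*(F)\big),\qquad\zeta=z-z_*(F).$$
If $x,Y$ are bounded and $F$ stays in a compact subset of $(0,1)$, then
$$\hat Dd=O(|d|+|\zeta|),\qquad r\partial_r\zeta=(1-Y^2)\zeta+O(|d|).\tag{8.7}$$
Indeed, by (8.5) and (8.6), both $\hat Dd-(0,\zeta)$ and $r\partial_r\zeta-(1-Y^2)\zeta$ are smooth functions of $(x,Y,F)$. The flat FLRW solution shows that they vanish when $d=0$.

### 8.2. Amplifying the blue-shift

Normalize $G=1$ on the axis $r=0$, and write $v=-\tau$. For the solution (1.2), let $\tau$ be the proper time remaining along the axis. There
$$\phi_{FLRW}=\bar Y\log\tau+\mathrm{const}+O(\tau^{4/3}),$$
and the error keeps its size under $\tau\partial_\tau$.

One can solve the equations with $\phi$ prescribed on the axis. To see this, put $\mathfrak h=\partial_r(r\phi)$, and let a bar denote the average over $[0,r]$. Then
$$\phi=\bar{\mathfrak h},\qquad Y=\mathfrak h-\bar{\mathfrak h},\qquad G=\exp\int_0^r\frac{Y^2}{2r'}dr',\qquad GF=\bar G,\qquad D\mathfrak h=-\frac{(G-\bar G)Y}{2r}.$$
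This is the reduction of [C1]. The characteristics of $D$ leave the axis, where $\mathfrak h=\phi$, and all the integrals start at $r=0$. Picard iteration along the characteristics gives local existence, uniqueness and persistence of regularity. Near a given smooth solution, it also gives existence and Lipschitz dependence in $C^k$ on compact sets, with the loss of one derivative.

The resulting spacetime is smooth at the axis. Indeed, take null coordinates with $u=v=-\tau$ on the axis. The axis values of $\phi$ determine the Taylor series there, and the equations are invariant under $(u,v,r)\mapsto(v,u,-r)$. So $r$ is odd and $\Omega,\phi$ are even to all orders.

Fix a smooth nondecreasing function $\Upsilon$ with $\Upsilon(a)=0$ for $a\le0$ and $\Upsilon(a)=a$ for $a\ge1$. For small $b,\tau_1>0$, prescribe
$$\phi|_{r=0}=\phi_{FLRW}-f(\tau),\qquad f(\tau)=b\,\Upsilon\big(\log(\tau_1/\tau)\big).$$
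The solution equals (1.2) for $\tau\ge\tau_1$. Let $p$ be the sphere where the ingoing cone $\{\tau=\tau_1\}$ meets $\{\eta=\pi/4\}$. Let $\Gamma$ be the future outgoing cone from $p$, and let $G_\Gamma(\tau)$ be the value of $G$ on it. We parametrize $\Gamma$ by $\bar v$, where $d\bar v=G\,dv$ and $\bar v(p)=0$.

**Proposition 8.1.** *There is an absolute constant $\Lambda$ with the following property. Let $b$ be small, and let $\tau_1$ be small in terms of $b$. Then the solution exists between the axis and $\Gamma$ for $0<\tau\le\tau_1$. Where $r\ge\Lambda\tau$,*
$$0.8\le Y\le0.83+Cr,\qquad0<F<1,\qquad|x|+|w|\lesssim1,\tag{8.8}$$
$$(G/G_\Gamma)^3\lesssim r\,e^{-3\bar Yf(r)}.\tag{8.9}$$
*Moreover,*
$$\int_\Gamma d\bar v\lesssim\tau_1^{0.65},\qquad\int_\Gamma\Big(\frac{dx}{d\bar v}\Big)^2d\bar v\lesssim b+\tau_1^{0.65}.\tag{8.10}$$

*Proof. Step 1: the inner region.* Fix a large $\Lambda$. The solution at a point with $r\le\Lambda\tau$ depends only on the axis data over $[\tau,C_\Lambda\tau]$. After rescaling and adding a constant to $\phi$, these data are $O_{\Lambda,k}(b)$-close in $C^k$ to those of flat FLRW. So the solution exists for $r\le\Lambda\tau$, and $|d|+|\zeta|\le C_\Lambda b$ on $r=\Lambda\tau$.

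Outgoing rays enter the remaining region through $\{r=\Lambda\tau\}$ or through $\{\tau=\tau_1\}$. On the latter set the solution is (1.2), for which
$$r=\sqrt{\sin2\eta}\,\sin\chi,\qquad1-F=\frac{\sin^2\chi}{\sin^22\eta},\qquad Y=\frac{2c}{\cos2\eta+\sin2\eta\cot\chi}.$$
There $\chi/\eta$ is close to $1$, and $d=O(\eta^2)=O(r^{4/3})$. Hence, for $\Lambda$ large and then $b$ small, at every entry point
$$0.81\le Y\le0.82+Cr,\quad0.5\le F\le0.76,\quad|x|+|w|\lesssim1,\quad|d|\le C_\Lambda(b+r).$$
Also $G\lesssim\Lambda^{1/3}$ on $r=\Lambda\tau$.

*Step 2: existence.* Assume, as a bootstrap hypothesis, that $Y$, $F$ and $\log r$ change by at most $0.01$ along each outgoing ray after entry. This gives the bounds on $Y$ and $F$ in (8.8). The radial equation for $x$ then gives $|x|\lesssim1$.

By (8.1), for $\Lambda\tau\le r'\le r$ on one ingoing cone,
$$(r/r')^{0.32}\le G(r)/G(r')\lesssim(r/r')^{0.35}.\tag{8.11}$$
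In particular $G\lesssim(r/\tau)^{0.35}$. The parameter $\varsigma$ of the flow of $\hat D$ satisfies
$$d\varsigma=\frac Gr\,|d\tau|\lesssim\Big(\frac\tau r\Big)^{0.65}\frac{|d\tau|}\tau.$$
So each ray has $\varsigma$-length $\lesssim\Lambda^{-0.65}$. For large $\Lambda$, (8.5) improves the bootstrap hypothesis. The bound on $w$ follows from (8.6).

*Step 3: the deviation from FLRW.* Let
$$J=\exp\int_{\Lambda\tau}^r(1-Y^2)\frac{dr'}{r'}=\frac r{\Lambda\tau}\Big(\frac{G(\Lambda\tau)}{G(r)}\Big)^2.$$
Then $(r/r')^{0.3}\lesssim J(r)/J(r')\le(r/r')^{0.36}$ for $r'\le r$. Let $\mathsf B$ be the supremum of $|d|/(b+r)$ over the part of the outer region where $\tau\ge\tau'$, for some $\tau'>0$. The second equation in (8.7) gives
$$|\zeta|\lesssim(C_\Lambda+\mathsf B)(bJ+r).$$
Along each outgoing ray, $\int J\,d\varsigma\lesssim\Lambda^{-0.29}$. The first equation in (8.7) then gives
$$\mathsf B\lesssim C_\Lambda+(C_\Lambda+\mathsf B)\Lambda^{-0.29}.$$
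We now fix $\Lambda$ so large that this bounds $\mathsf B$, independently of $\tau'$. On $\Gamma$ we have $r\approx1$, and therefore
$$|z|\lesssim1+b\,\tau^{-1}G_\Gamma^{-2}\quad\text{on }\Gamma.\tag{8.12}$$

*Step 4: the blue-shift.* At the entry points, $\phi=\bar Y\log r-f(r)+O(1)$. By (8.5) this persists along the outgoing rays. Since $\frac12Y^2\ge\bar YY-\frac13$, integration along an ingoing cone gives
$$\log\frac{G_\Gamma}{G}\ge\bar Y\big(\phi|_\Gamma-\phi\big)+\tfrac13\log r-C\ge-\tfrac13\log r+\bar Yf(r)-C.$$
This is (8.9). At $r=\Lambda\tau$ it says that $\tau G_\Gamma^3\gtrsim e^{3\bar Yf(\tau)}$.

The first bound in (8.10) follows from $G_\Gamma\lesssim\tau^{-0.35}$. For the second, use $dx/d\bar v=z/r$ and (8.12):
$$\int_\Gamma z^2\,d\bar v\lesssim\tau_1^{0.65}+b^2\int_0^{\tau_1}\frac1{\tau G_\Gamma^3}\frac{d\tau}\tau\lesssim\tau_1^{0.65}+b^2\int_0^\infty e^{-3\bar Yb\Upsilon(a)}da\lesssim\tau_1^{0.65}+b.\qquad∎$$

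### 8.3. The shell

The function $x(\bar v)$ is free characteristic data on $\Gamma$. We keep it up to a late cone $\{\tau=\tau_*\}$, replace it afterwards, and solve toward the future.

**Proposition 8.2.** *Fix $b,\tau_1$ as above, and let $\epsilon>0$. There are $\tau_*>0$ and a smooth continuation of $x$ beyond $\{\tau=\tau_*\}$ with the following properties. It is defined on a $\bar v$-interval of length less than $\epsilon$, on which $\|dx/d\bar v\|_{L^2}<\epsilon$. The resulting solution contains an open family of outgoing radial null geodesics along which $r\to0$ and, eventually,*
$$|\mathbf{Weyl}|^2\ge8|\mathbf{Ric}|^2+12r^{-4}.\tag{8.13}$$

*Proof. Step 1: the data.* Let $L$ be a large absolute constant and let $r_*$ be small. Put $\tau_*=r_*/(\Lambda L^3)$. Divide all lengths by $r_*$. Change $v$ affinely so that the cone $\{\tau=\tau_*\}$ becomes $\{v=0\}$, with $G=1$ at $r=1$.

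A subscript $0$ denotes values on this cone, for $L^{-3}\le r\le R$, where $R$ is the radius at which the cone meets $\Gamma$. We extend $Y_0,G_0,M_0,\theta_0$ as constants for $r>R$. By (8.8),
$$|Y_0|+|r\partial_rY_0|\lesssim1,\qquad|M_0|\le rG_0,\qquad|\theta_0|\lesssim G_0,\qquad0<Y_0\le0.85\ \text{ for }r\le1.$$
The bounds (8.11) hold for $G_0$ up to $r=R$.

On $\Gamma$, for $0\le v\le L^{-3}$, prescribe
$$G=G_0(R),\qquad\theta=\theta_0(R)+\Theta(v).$$
Here $\Theta$ is smooth, vanishes for $v\ge L^{-6}$, and satisfies $\int\Theta^2=1$ and $\int\Theta'^2\lesssim L^{12}$. We also require that $x$ join the earlier data smoothly. This can be arranged on an arbitrarily short interval, at arbitrarily small cost in $H^1$.

In the original units, $d\bar v=r_*G_0(R)\,dv$ and $x=\theta/G_0(R)$. So the new interval has length $\lesssim r_*^{0.65}$. By (8.9),
$$\int\Big(\frac{dx}{d\bar v}\Big)^2d\bar v\lesssim\frac{L^{12}}{r_*G_0(R)^3}\lesssim L^{12}e^{-3\bar Yf(r_*)}.$$
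Both quantities tend to zero as $r_*\to0$.

*Step 2: two perturbative rectangles.* Let $(v_+,r_-)$ be either $(L^{-6},L^{-2})$ or $(L^{-3},L^{-1})$. Consider the region swept out, for $0\le v\le v_+$, by the outgoing rays that start at radii in $[r_-,R]$. Put
$$\omega(r)=\frac{L^{-3}}r+\frac{v_+(1+rG_0)}{r^2},\qquad e(v)=\int_0^v\Theta^2.$$
For $r\ge r_-/2$ we have $\omega\lesssim L^{-1}$. By (8.11), $\omega$ and $\omega G_0$ decay at least like $r^{-0.3}$ between any two radii, up to a constant factor.

For a large constant $A$, make the bootstrap assumptions
$$|Y|\le A,\quad|\theta-\Theta|\le A(G_0+r^{-1}),\quad|M|\le A(1+rG_0),\quad\tfrac12\le G/G_0\le2.$$
Note that $\int|\Theta|\le L^{-3}$. By (8.2), $\log r$ and $Y$ change by $O_A(\omega)$ along outgoing rays. With (8.1), this gives
$$Y=Y_0(r)+O_A(\omega),\qquad G=G_0(r)\big(1+O_A(\omega)\big).\tag{8.14}$$

Along such a ray, $\int_0^v\theta^2=e(v)+O_A(\omega(1+rG_0))$. Also, $r+M_0/G_0$ is a uniformly Lipschitz function of $r$. The last equation in (8.2) therefore gives
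$$M=M_0(r)+e(v)+O_A\big(\omega(1+rG_0)\big).\tag{8.15}$$
Integrating the equation for $\theta$ inward from $\Gamma$, we get
$$\theta=\theta_0(r)+\Theta(v)-e(v)\int_r^R\frac{Y_0}{2r'^2}\,dr'+O_A\big(\omega(G_0+r^{-1})\big).\tag{8.16}$$
Choose $A$ large and then $L$ large. Then (8.14)–(8.16) improve the bootstrap assumptions. So the solution exists in both rectangles and obeys these estimates.

*Step 3: the trapped region.* Consider the rectangle $L^{-6}\le v\le L^{-3}$ between the outgoing rays that start at $r=L^{-2}$ and at $r=L^{-1}$.

On its ingoing past edge, (8.14) gives $|Y|<1$. On its outgoing past edge we have $\Theta=0$, $e=1$ and $r\approx L^{-1}$. So (8.15) and (8.16) give
$$M=1+O(L^{-1}),\qquad|X|\le0.85+O(L^{-1})<1$$
on that edge. Since $\partial_rM<0$, we have $M\ge\frac12$ wherever the solution is defined in the rectangle.

From (8.1) and (8.2),
$$-r\partial_rX=Y-X\Big(1+\frac{rG}M\Big),\qquad\frac{2r^2}MDY=X-Y\Big(1+\frac{rG}M\Big).$$
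At a first point where $\max(|X|,|Y|)=1$, the function attaining this value would be strictly decreasing in modulus toward the future. This is impossible. Thus $|X|,|Y|<1$, and the solution continues as long as $r$ stays away from zero.

Along the rays that start at radii in $(L^{-2},2L^{-2})$, we have $r^2\le5L^{-4}$ at $v=L^{-6}$, and $D(r^2)\le-\frac12$ afterwards. So $r\to0$ before $v=L^{-3}$. Since $F<0$ and $|XY|<1$, (8.4) gives
$$|\mathbf{Weyl}|^2\ge\tfrac43r^{-4}\big(3+\tfrac52|F|\big)^2,\qquad|\mathbf{Ric}|^2\le r^{-4}F^2.$$
This proves (8.13). ∎

### 8.4. Cauchy data on $\mathbb S^3$

**Lemma 8.3.** *Let $x$ be smooth data on $\Gamma\cap\{0\le\bar v\le\ell\}$ that agree with the FLRW values to infinite order at $p$. If $\ell+\|x'\|_{L^2}$ is small, then $x$ is induced by smooth spherically symmetric Cauchy data on $\mathbb S^3$ that equal the FLRW data inside $p$. Moreover $\mathcal D_2\to0$ as $\ell+\|x'\|_{L^2}\to0$, uniformly for small $\tau_1$.*

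*Proof.* Use double null coordinates with $u=0$ and $v=\bar v$ on $\Gamma$. Along $\Gamma$,
$$r_v=\tfrac12F,\qquad\phi_v=\frac xr,\qquad F_v=\frac{F(1-F)-2x^2}{2r},\qquad(\log\Omega^2)_v=\frac{1-F}{2r}.$$
On $v=0$, $u\le0$, take the FLRW values. For small $\ell$, Picard iteration solves (8.3) on $[-C\ell,0]\times[0,\ell]$ with uniform $C^1$ bounds. The null constraints propagate. Differentiating (8.3) and using Gronwall's inequality gives
$$|\Phi_{uu}|+|\Phi_{uv}|\lesssim1,\qquad|\Phi_{vv}|\lesssim1+|x'(v)|.\tag{8.17}$$

The slice $\{\eta=\pi/4\}$ is a geodesic of the quotient metric. Continue it from $p$ as a geodesic, with arclength $\chi$, until $v=\ell$. The induced data have the form
$$\mathring h=d\chi^2+r^2g_{\mathbb S^2},\qquad\mathring k=a\,r^2g_{\mathbb S^2},$$
for functions $r$ and $a$ of $\chi$. The constraints (1.3) read
$$\mathring\pi^2+\mathring\phi'^2=-\frac{4r''}r+\frac{2(1-r'^2)}{r^2}+2a^2,\qquad\mathring\pi\mathring\phi'=-2a'-\frac{2ar'}r.\tag{8.18}$$

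The new segment has length $O(\ell)$. By (8.17), the functions $r',a,\mathring\pi,\mathring\phi'$ are $o(1)$-close to their FLRW values on it, in $H^1$ and in $L^\infty$. By (8.18), $r-\sin\chi$ is then $o(1)$ in $H^3$, and $a$ is $o(1)$ in $H^2$. Both vanish inside $p$.

Extend these two functions smoothly, with norms $o(1)$, so that they vanish for $\chi\ge\pi/2$. The equations (8.18) determine $(\mathring\pi\pm\mathring\phi')^2$, and both expressions are $H^1$-close to $6$. Take positive square roots, and integrate $\mathring\phi'$ from $\chi=0$. This gives smooth data that satisfy (1.3), with $\mathcal D_2=o(1)$. ∎

## 9. The main theorem

**Theorem 9.1 (Stability holds exactly when $s>2$).**

**(I) Stability.** *Let $s>2$ and let $\varepsilon_*>0$ be small. There is $\delta_*>0$ such that the following holds for all smooth data that satisfy (1.3) and $\mathcal D_s<\delta_*$.*

*The maximal globally hyperbolic development is $\mathbb R\times\mathbb S^3$, with*
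$$\mathbf g=-n^2dT^2+\mathbf h(T),\qquad\Box_{\mathbf g}T=0,$$
*and the data are induced on $\{T=0\}$. Let $k$ be the Weingarten map of the slices. The statements below concern $T\to-\infty$. They also hold at the other end, after replacing $(T,\phi)$ by $(-T,-\phi)$.*

***Convergence.*** *There are smooth fields $\mathbf K_0,A_0,\mathbf h_0,n_0,B_0$ on $\mathbb S^3$ such that*
$$\big(nk,\ \partial_T\phi,\ \mathbf h\,e^{-2T\mathbf K_0},\ ne^{-T\operatorname{tr}\mathbf K_0},\ \phi-A_0T\big)=(\mathbf K_0,A_0,\mathbf h_0,n_0,B_0)+O\big(e^{(2-\varepsilon_*)T}\big)\tag{9.1}$$
*in every $C^l$, with constants that depend on $l$ and on the data. The limits are within $\varepsilon_*$, in $C^0$, of the FLRW values $(\frac12\mathrm{Id},\,c,\,2\gamma,\,\sqrt2,\,0)$. The normalized fields $\mathcal K=\mathbf K_0/\operatorname{tr}\mathbf K_0$ and $\mathcal A=A_0/\operatorname{tr}\mathbf K_0$ satisfy*
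$$\operatorname{tr}\mathcal K=\operatorname{tr}\mathcal K^2+\mathcal A^2=1.$$

***Quantities that blow up.*** *Uniformly on $\mathbb S^3$, the mean curvature $H=\operatorname{tr}k$ tends to infinity, and*
$$H^{-4}|\mathbf{Ric}|^2\to\mathcal A^4=\tfrac49+O(\varepsilon_*),\qquad\limsup H^{-4}\big||\mathbf{Weyl}|^2\big|=O(\varepsilon_*^2).\tag{9.2}$$

***Geodesic incompleteness.*** *Every causal geodesic is incomplete in both directions, and the spacetime is $C^2$-inextendible.*

**(II) Instability.** *For every $\delta_*>0$ there are smooth data that satisfy (1.3) and $\mathcal D_2<\delta_*$, and whose maximal development has the following property. It contains past-inextendible, incomplete null geodesics along which $|\mathbf{Weyl}|^2\to\infty$ and eventually $|\mathbf{Weyl}|^2\ge8|\mathbf{Ric}|^2$. Hence (9.2) fails for these data, in any foliation, and (I) is false for every $s\le2$.*

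*Proof of (I).* The map $(\mathring k,\mathring\phi)\mapsto(-\mathring k,-\mathring\phi)$ preserves $\mathcal D_s$ and exchanges the two ends. It therefore suffices to treat $T=\log t\le0$. The time functions on the two halves fit together smoothly, since they solve the wave equation with the same Cauchy data.

By Corollary 7.2, the solution exists for $0<t\le1$. We remove the shift by passing to coordinates that are constant along $\partial_t-\beta$. By Proposition 7.4, these coordinate changes and their inverses are bounded in every $C^l$, and they converge as $t\to0$.

In the new coordinates (3.4) holds without errors, and (3.7) gives $t\partial_tK=O(t^{2-C_0\kappa})$ in every $C^l$. Choose $\kappa\ll\varepsilon_*$. Integration then gives (9.1), where $\mathbf K_0$ and $A_0$ are the limits of $\frac12\mathrm{Id}+K^\sharp$ and $c+\Pi$.

To show that the limits are close to the FLRW values, we use only estimates that are uniform in the data. In the wave gauge, (6.3) gives
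$$|K_0|\lesssim t_0^{\sigma/4},\qquad\|K-K_0\|_\infty=O_2(t^{\sigma/4}).$$
By Proposition 6.1, the errors in (3.4) are also $O_2(t^{\sigma/4})$. So the quantities (7.3) change by $O(t_0^{\sigma/8})$ on $(0,t_0]$. At $t_0$ they are close to the limiting FLRW values, by Lemma 4.2.

The same estimates and Lemma 4.2 make $\int_0^1(\|\beta\|_\infty+\|\nabla\beta\|_\infty)\,dt$ small. Thus the coordinate change is $C^1$-close to the identity. Taking $t_0$ and then $\delta_*$ small proves the claim.

The trace of $\mathbf K_0$ is close to $\frac32$. Hence $n\to0$ exponentially in $T$, and $H=n^{-1}\operatorname{tr}(nk)\to\infty$. After division by $H^2$, the spatial derivative terms in the Gauss and Codazzi equations are $O(t^{1-C_0\kappa})$ in an orthonormal frame. The Hamiltonian constraint therefore gives $\operatorname{tr}\mathcal K^2+\mathcal A^2=1$, and (1.1) gives the first limit in (9.2).

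Likewise, after division by $H^2$, the magnetic part of the Weyl tensor tends to zero. Its electric part tends to the trace-free part of $\mathcal K-\mathcal K^2$, which is $O(\varepsilon_*)$. This proves (9.2).

Write the tangent of a causal geodesic as $\mathsf E(n^{-1}\partial_T+\mathsf v)$, with $\mathsf v$ spatial and $|\mathsf v|_{\mathbf h}\le1$. The geodesic equation gives
$$\frac{d\log\mathsf E}{dT}=-\mathbf h(nk\,\mathsf v,\mathsf v)-\mathsf v(n).$$
Near the singularity $nk$ is positive and $|\mathsf v(n)|\lesssim e^{T/2}$. So $\mathsf E$ is bounded below as $T\to-\infty$, and the affine length $\int n\mathsf E^{-1}dT$ is finite.

The compact slices are Cauchy hypersurfaces, and $|\mathbf{Ric}|^2\to\infty$ at both ends of every inextendible causal geodesic. Hence the development is $C^2$-inextendible, and in particular maximal.

*Proof of (II).* Choose $b$ small, then $\tau_1$ small, and then $\epsilon$ small in Proposition 8.2. By (8.10), the resulting data on $\Gamma$ make $\ell+\|x'\|_{L^2}$ as small as we wish. Lemma 8.3 gives Cauchy data with $\mathcal D_2<\delta_*$.

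The FLRW region $\{\tau\ge\tau_1\}$ and the regions constructed in Section 8 fit together smoothly. To the future of the initial slice, in the orientation of Section 8, their union contains the causal past of each of its points. Its interior therefore embeds in the maximal development.

The geodesics of Proposition 8.2 lie in this interior. By (8.13), they are inextendible and have the stated curvature behavior. They are incomplete because, by Raychaudhuri's equation, $r$ is a concave and eventually decreasing function of the affine parameter. ∎

## References

- [AIT] A. Ai, M. Ifrim, D. Tataru, *The time-like minimal surface equation in Minkowski space: low regularity solutions*, arXiv:2110.15296.
- [BO] F. Beyer, T. A. Oliynyk, *Localized big bang stability for the Einstein-scalar field equations*, arXiv:2112.07730.
- [BOZ] F. Beyer, T. A. Oliynyk, W. Zheng, *Localized past stability of the subcritical Kasner-scalar field spacetimes*, arXiv:2502.09210.
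- [CG] Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).
- [C1] D. Christodoulou, *The problem of a self-gravitating scalar field*, Comm. Math. Phys. 105 (1986).
- [C2] D. Christodoulou, *The formation of black holes and singularities in spherically symmetric gravitational collapse*, Comm. Pure Appl. Math. 44 (1991).
- [C3] D. Christodoulou, *Examples of naked singularity formation in the gravitational collapse of a scalar field*, Ann. of Math. 140 (1994).
- [C4] D. Christodoulou, *The instability of naked singularities in the gravitational collapse of a scalar field*, Ann. of Math. 149 (1999).
- [FU] D. Fajman, L. Urban, *Cosmic Censorship near FLRW spacetimes with negative spatial curvature*, arXiv:2211.08052.
- [FRS] G. Fournodavlos, I. Rodnianski, J. Speck, *Stable Big Bang formation for Einstein's equations: the complete sub-critical regime*, arXiv:2012.05888.
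- [F] A. Franco-Grisales, *Localized formation of quiescent big bang singularities*, arXiv:2604.02104.
- [FR] A. Franco-Grisales, H. Ringström, *Complete asymptotics in the formation of quiescent big bang singularities*, arXiv:2602.02373.
- [KR] S. Klainerman, I. Rodnianski, *Rough solutions of the Einstein-vacuum equations*, Ann. of Math. 161 (2005).
- [KRS] S. Klainerman, I. Rodnianski, J. Szeftel, *The bounded $L^2$ curvature conjecture*, arXiv:1204.1767.
- [JL] J. Li, *Interior instability of naked singularities of a scalar field*, arXiv:2508.07655.
- [WL] W. Li, *Scattering towards the singularity for the wave equation and the linearized Einstein–scalar field system in Kasner spacetimes*, preprint (2024).
- [OPR] H. Oude Groeniger, O. Petersen, H. Ringström, *Formation of quiescent big bang singularities*, arXiv:2309.11370.
- [RS1] I. Rodnianski, J. Speck, *A regime of linear stability for the Einstein-scalar field system with applications to nonlinear Big Bang formation*, arXiv:1407.6293.
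- [RS2] I. Rodnianski, J. Speck, *Stable Big Bang formation in near-FLRW solutions to the Einstein-scalar field and Einstein-stiff fluid systems*, arXiv:1407.6298.
- [SZ] J. Singh, W. Zheng, *Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability*, arXiv:2605.16095.
- [ST] H. F. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005), 291–366.
- [Sp] J. Speck, *The maximal development of near-FLRW data for the Einstein-scalar field system with spatial topology $\mathbb S^3$*, arXiv:1709.06477.
- [Z] W. Zheng, *Localized Big Bang stability of spacetime dimensions $n\ge4$*, arXiv:2601.21677.
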